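# Trading in Turn: Equilibrium in the Continuous Double Auction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the continuous double auction with privately informed buyers and sellers. Wilson (1987) proposed an equilibrium in which waiting games alternate with Dutch auctions and traders transact in order of their gains from trade, but he verified only necessary conditions. We construct such an equilibrium explicitly, for every market with $N\ge3$ traders, when all types are independent draws from one distribution and traders are impatient. With uniform types it realizes exactly the share $1-2/(N(N-1))$ of the first-best surplus, net of delay. If traders are perfectly patient and each side has at least two of them, no equilibrium of this form exists. (*JEL* C78, D44, D82)

## 1 Introduction

Many markets let buyers and sellers call out prices and accept one another's offers at any moment. This institution, the continuous double auction, is used in trading pits and in most laboratory markets. Since Smith (1962), experiments have found that it captures nearly all gains from trade, even with a handful of traders who know only their own values. We ask whether this can be the equilibrium behavior of strategic traders.

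Consider four buyers and four sellers whose values and costs are uniform on $[0,1]$. A buyer with value $0.8$ would like to hide his eagerness and wait for a better price. If he waits too long, a rival may buy from the cheapest seller. Once he bids, the sellers face the same dilemma. Every offer, and every minute without one, changes what the traders believe about each other.

Wilson (1987) proposed how such a market might work. All traders wait until the most eager buyer or seller makes an offer. That trader improves the offer, as in a Dutch auction, until the most eager trader on the other side accepts. The process then restarts. This is the standard game-theoretic account of the institution, and it has been tested in the laboratory (Friedman 1993; Cason and Friedman 1996). But Wilson checked only necessary conditions. To our knowledge, it has remained open whether an equilibrium of this form exists in any market with two or more traders on each side.

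We settle the question when all types are independent draws from one distribution. Theorem 1 shows that competition alone cannot sustain the pattern: with perfectly patient traders, it is never an equilibrium. Theorem 2 shows that any positive discount rate suffices, and gives the time and price of every trade. In our example, a first pair with value $0.8$ and cost $0.2$ trades when the discount factor has fallen to $4095/4096$. A second pair with value $0.6$ and cost $0.4$ waits until it is $65/81$.

The difficulty is that each trade has one price, and this price must give the right incentives to both parties. By payoff equivalence, the timing of trades determines both the buyer's and the seller's information rent. The two rents must add up to the pair's surplus after every history. We find a timing rule with this property. A single convexity argument then covers all ways of imitating other types, including bidding early and later backing out.

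Theorem 3 computes the cost of delay exactly. The market in our example realizes $27/28$ of the first-best surplus, and in general the proportional loss is of order $1/N^2$.

The construction has two limitations. It does not cover correlated types, or different distributions for buyers and sellers. In the baseline market it also uses beliefs under which an unexpected offer changes opinions about traders other than its author. Section 5 removes the second limitation under each of two variants of the trading rules.

Section 2 sets out the model, Section 3 gives the two main theorems, and Section 4 treats welfare and prices. Section 5 discusses beliefs and Section 6 concludes. Proofs not given in the text appear in the appendix.

### 1.1 Related Literature

**Continuous Double Auctions.** The closest work is Wilson (1987), to whom the pattern of play is due. Gode and Sunder (1993) and Gjerstad and Dickhaut (1998) explain the experimental findings without equilibrium play. Ruijgrok (2012) solves a game in which one item is traded and traders are called on in random order. Our traders choose when to act, and the market runs through many trades.

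**Bargaining and Sequential Auctions.** Cramton (1984, 1992) constructs equilibria in which one buyer and one seller reveal their types through delay. Ausubel and Deneckere (1993) and Čopič and Ponsatí (2008) implement static trading rules by treating the discount factor as a probability of trade, as we do. Deterring offers by optimistic beliefs is also standard in this literature. Our prices are conditional expectations of dominant-strategy payments, as in the one-sided market of Bulow and Klemperer (1994). The proof of Theorem 1 applies payoff equivalence to the game paused at an intermediate history, a technique that Hirsch and Tang (2025) use to rule out assortative outcomes in queues. It combines this with the rent accounting of Myerson and Satterthwaite (1983).

**Call Markets.** In sealed-bid double auctions the proportional loss falls with the square of market size (Rustichini, Satterthwaite, and Williams 1994). For uniform types, no mechanism with voluntary participation and no subsidy has a better rate (Satterthwaite and Williams 2002). We obtain this rate with decentralized trades at different prices. Our timing rule is related to the trade reduction of McAfee (1992), but it leaves no money to an auctioneer.

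## 2 Model

### 2.1 Setup

There are $m\ge1$ buyers and $n\ge1$ sellers, with $N=m+n\ge3$. Each trades at most one unit. A trader's *type* is his private value or cost. Types are independent draws from a distribution $F$ on $[0,1]$ whose density lies between $1/L$ and $L$ for some $L\ge1$. Write $\bar F=1-F$. Let $v_1>\dots>v_m$ be the ordered values and $c_1<\dots<c_n$ the ordered costs.

Time runs over $[0,T)$, where $T\le\infty$. A trade at time $t$ and price $p$ gives a buyer with value $v$ the payoff $\delta(t)(v-p)$, and a seller with cost $c$ the payoff $\delta(t)(p-c)$. A trader who never trades gets zero.

Traders are *patient* if $\delta\equiv1$. They are *impatient* if $\delta$ decreases continuously and strictly from $1$ to $0$. The leading case is $\delta(t)=e^{-rt}$ with $r>0$. One can also read $\delta(t)$ as the probability that the market is still open.

### 2.2 Game Procedure

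A *quote* is a continuous schedule of prices in $[0,1]$ from the present time onward. A buyer's quote is a bid and a seller's is an ask. At most one quote stands at a time. Play proceeds in rounds.

**Planning.** Each remaining trader privately chooses a time, possibly the present or never, and an action. He may post a quote, which replaces any standing quote. He may instead accept a standing quote from the other side at its price at the chosen time.

**Execution.** The earliest plan is carried out and publicly observed. The other plans lapse unobserved. In a tie, acceptances precede quotes, and remaining ties are broken at random. After an acceptance, the two parties leave and the quote is removed.

### 2.3 Discussion of Game Procedure

Schedules let us describe a gradually improving offer with finitely many moves. They carry no commitment, because the author may replace a schedule at any moment. In particular, a buyer can *withdraw* by bidding $0$, and a seller by asking $1$. A quote does bind at its current price, since acceptances have priority. Any trader may interrupt any other.

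### 2.4 Equilibrium

A history lists the past events and the current time. An *equilibrium* is a perfect Bayesian equilibrium: strategies are optimal at every history, and beliefs follow Bayes' rule wherever it applies. We require optimality of the endpoint types $0$ and $1$ only when some trader's belief gives them positive probability.

**Definition 1.** An equilibrium is a *Wilson equilibrium* if traders on the same side use the same pure strategy, trade has positive probability, and, with probability one, play at the opening and after each trade has the following form.

1. *Waiting game.* There are continuous cutoffs, $v(t)$ nonincreasing and $c(t)$ nondecreasing. They start from the types of the last pair to trade, or from $1$ and $0$ at the opening. Nobody quotes until a cutoff reaches the type of a remaining trader on its side. That trader, the *leader*, then quotes.
2. *Dutch auction.* The leader's quote improves continuously and nobody else quotes. A trader on the other side plans to accept if and only if he has positive gains from trade with the leader. Types with larger gains plan to accept strictly earlier.

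This definition records the pattern of play in Wilson's proposal. It does not impose his particular formulas, endgame, or off-path beliefs.

## 3 Results

### 3.1 Benchmark: Patient Traders

One might expect the fear of being preempted to take the place of discounting. It does not.

**Theorem 1.** *If traders are patient and $m,n\ge2$, there is no Wilson equilibrium. This remains true if buyers and sellers have different distributions with densities between $1/L$ and $L$.*

The proof, in Appendix B, pauses the first waiting game near its end. If the cutoffs meet, the market is by then almost bilateral, and the required rents exceed the available surplus. If they stay apart, the last types to lead earn a profit bounded away from zero, and slightly less eager types imitate them.

### 3.2 Main Results

For $k\le\min\{m,n\}$ and $0\le c<v\le1$, define
$$
X_k(v,c)=1-\left(\frac{F(c)}{F(v)}\right)^{m-k}\left(\frac{\bar F(v)}{\bar F(c)}\right)^{n-k},\tag{1}
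$$
with $0^0=1$. Set $X_k(v,c)=0$ if $v\le c$ or $k>\min\{m,n\}$. Expression (1) is the probability that some other trader's type lies between $c$ and $v$, given $(v_k,c_k)=(v,c)$.

Call $k$ *active* if $k\le\min\{m,n\}$ and $2k<N$. The second condition excludes only $k=m=n$. For active $k$, we have $X_k(v,c)>0$ whenever $v>c$.

**Theorem 2.** *If traders are impatient, a Wilson equilibrium exists. In it, with probability one, the buyer with value $v_k$ and the seller with cost $c_k$ trade if and only if $X_k(v_k,c_k)>0$. They do so at the time $t$ given by $\delta(t)=X_k(v_k,c_k)$, and at the price $P_k(v_k,c_k)$ defined in (2).*

We first derive the prices. Fix a buyer, and let $\theta$ be the types of the other traders. If he behaved as type $s$, his discount factor under (1) would be
$$
x^B(s;\theta)=X_l(s,c_l),\qquad l=1+\#\{\text{other buyers with value}\ge s\}.
$$
For a seller, let $x^S(s;\theta)=X_l(v_l,s)$, where $l-1$ other sellers have cost at most $s$. Both are zero if $l>\min\{m,n\}$. The associated information rents are
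$$
R^B(w;\theta)=\int_0^w x^B(s;\theta)\,ds,\qquad R^S(z;\theta)=\int_z^1x^S(s;\theta)\,ds .
$$
We often suppress $\theta$.

**Lemma 1.** *The function $x^B$ is nondecreasing in $s$ and nonincreasing in each coordinate of $\theta$. The reverse holds for $x^S$. For any $w$ and $v$, the expression $R^B(s)+(w-s)x^B(s)$ is maximized over $s\le v$ at $s=\min\{w,v\}$.*

Now condition on $(v_k,c_k)=(v,c)$ with $v>c$. The $m-k$ lower values are independent draws from $F$ restricted to $[0,v]$. The $n-k$ higher costs are independent draws from $F$ restricted to $[c,1]$. Let $\lambda_k^B(s\mid v,c)$ be the conditional expectation of $x^B(s)$ for the $k$th buyer. Let $\lambda_k^S(s\mid v,c)$ be that of $x^S(s)$ for the $k$th seller. The next identity is the reason for choosing (1).

**Lemma 2.** *For every $s\in(c,v)$,*
$$
\lambda_k^B(s\mid v,c)+\lambda_k^S(s\mid v,c)=X_k(v,c).
$$

The buyer's $x^B(s)$ vanishes for $s\le c$, and the seller's $x^S(s)$ vanishes for $s\ge v$. Integrating over $s$ therefore shows that the pair's expected rents sum to its discounted surplus $(v-c)X_k(v,c)$. For active $k$, we can thus define one price by two equal expressions:
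$$
P_k(v,c)=v-\frac{\mathbb E[R^B(v)\mid v_k=v,c_k=c]}{X_k(v,c)}
=c+\frac{\mathbb E[R^S(c)\mid v_k=v,c_k=c]}{X_k(v,c)}.\tag{2}
$$

**Lemma 3.** *For active $k$, the price $P_k(v,c)$ lies in $(c,v)$, is continuous, and is strictly increasing in each argument.*

**Example 1.** Let $m=n=2$ and let $F$ be uniform. Then $X_1(v,c)=\frac{v-c}{v(1-c)}$ and $\lambda^B_1(s\mid v,c)=\frac{s-c}{v(1-c)}$. The first pair splits the difference: $P_1(v,c)=(v+c)/2$.

We next describe the strategies. *Stage $k$* is the play after $k-1$ trades. It starts from the cutoffs $(\bar v,\underline c)$ at which the previous stage ended, or from $(1,0)$ if $k=1$. If $k$ is not active, nobody acts. Otherwise there are three phases.

**Pause.** The cutoffs stay fixed and nobody acts until $\delta(t)=X_k(\bar v,\underline c)$. The first stage has no pause. In later stages this time does not precede the previous trade, because $X_k\le X_{k-1}$.

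**Waiting.** The cutoffs are $v(t)=\bar v-u(t)$ and $c(t)=\underline c+u(t)$, where $u(t)$ solves
$$
X_k(v(t),c(t))=\delta(t).\tag{3}
$$
The left side falls continuously and strictly to zero as the cutoffs approach their midpoint, so $u(t)$ is well defined. A buyer with value $w$ quotes as soon as $v(t)\le w$. A seller with cost $z$ quotes as soon as $c(t)\ge z$.

**Dutch auction.** Suppose a buyer leads when his cutoff is $v<1$. That cutoff freezes, while $c(t)$ continues to solve (3) and so rises toward $v$. His bid is the schedule $P_k(v,c(t))$, which increases by Lemma 3. A seller with cost $z$ accepts as soon as $c(t)\ge z$. Other buyers do nothing. The leader withdraws as soon as his bid is at least his true value, which never happens on the equilibrium path. A seller who leads at a cutoff $c>0$ behaves symmetrically.

A quote is *regular* if it is posted in the waiting phase and is the schedule just described. A history is regular if all its quotes are. (No quote is regular at time $0$. Buyers of type $1$ and sellers of type $0$, who have probability zero, simply wait for the first event.)

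At a regular history, a trader who has led or accepted is believed to have his *apparent type*, the cutoff at which he acted. The remaining types are believed to be independent draws from $F$, restricted to $[0,v(t)]$ for buyers and to $[c(t),1]$ for sellers.

**Lemma 4.** *There are beliefs and sequentially rational strategies at irregular histories under which the author of the first irregular quote earns at most zero, whatever he does next. He earns exactly zero if that quote is a withdrawal and he then follows his strategy.*

*Proof of Theorem 2.* Under these strategies, the best remaining traders act first. Suppose $k$ is active and $v_k>c_k$. Since the waiting cutoffs converge to a common point, one of the two traders leads, and the other later accepts. At that moment the cutoffs equal $(v_k,c_k)$, so (3) gives the stated time. Play has the form in Definition 1, and beliefs follow Bayes' rule.

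By Lemma 4, it remains to check optimality at regular histories. We do so for a buyer with value $w$. Reflecting types and prices about $1/2$ gives the argument for sellers.

Suppose first that he is the leader. His only choice is when to replace his bid, and afterward he earns at most zero. The bid is increasing, so it is optimal to keep it exactly as long as it is below $w$.

Suppose next that he is not the leader, and let $v$ be the buyers' current cutoff. Let $\theta$ list the other traders' types, with those who have already acted entered at their apparent types. Put $\hat w=\min\{w,v\}$ and
$$
\Phi(\theta)=R^B(\hat w;\theta)+(w-\hat w)\,x^B(\hat w;\theta)\ \ge 0 .
$$
We claim that no continuation strategy earns more than $\mathbb E[\Phi]$.

Consider any strategy, and any regular history $h$ that ends with his trade. Say it is the $l$th trade, his apparent type is $s\le v$, and the seller's is $c$. His own actions convey nothing about $\theta$, and every other trader acts when a cutoff reaches his type. Conditional on $h$, therefore, the remaining values are independent draws below $s$ and the remaining costs are independent draws above $c$. This is the distribution used in (2), and $x^B(s;\theta)=X_l(s,c)$ almost surely. His payoff is
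$$
X_l(s,c)\big(w-P_l(s,c)\big)=\mathbb E\big[R^B(s)+(w-s)x^B(s)\mid h\big]\le\mathbb E[\Phi\mid h],\tag{4}
$$
by (2) and Lemma 1. In every other event he either never trades or posts an irregular quote, so he earns at most $0\le\Phi$. Taking expectations proves the claim.

The prescribed strategy attains this bound. Almost surely, he trades with apparent type $\hat w$ if $x^B(\hat w;\theta)>0$, and then (4) is an equality. If $x^B(\hat w;\theta)=0$, he does not trade, and $\Phi(\theta)=0$ by monotonicity. ∎

## 4 Welfare

Every profitable pair eventually trades, except the last pair when $m=n$. The remaining loss comes from delay. Let $W^*=\mathbb E\sum_k(v_k-c_k)^+$ be the first-best surplus, and let $W$ be the expected discounted surplus in the equilibrium of Theorem 2. Let $y_1>\dots>y_N$ be the ordered types of all traders.

**Theorem 3.** *The expected loss is*
$$
W^*-W=\frac{mn}{N(N-1)}\,\mathbb E[y_n-y_{n+1}].
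$$
*Consequently $W/W^*\ge1-\dfrac{2L^2}{N(N-1)}$. For uniform $F$, equality holds with $L=1$.*

*Proof.* The loss is $\mathbb E\sum_k(v_k-c_k)^+\big(1-X_k(v_k,c_k)\big)$. Let $A_k$ be the event that $v_k>c_k$ and no type lies between them. By the interpretation of (1), the loss equals $\mathbb E\sum_k(v_k-c_k)\mathbf 1_{A_k}$.

On $A_k$, exactly $k-1$ buyers and $n-k$ sellers lie above $v_k$, so $(v_k,c_k)=(y_n,y_{n+1})$. Conversely, suppose $y_n$ belongs to a buyer and $y_{n+1}$ to a seller. If the top $n$ types include $k$ buyers, then the bottom $m$ include $k$ sellers, and $A_k$ occurs for this $k$ alone.

The assignment of roles to the ordered types is uniformly random and independent of $y$, a fact also exploited by Babaioff, Goldner, and Gonczarowski (2020). So $y_n$ belongs to a buyer and $y_{n+1}$ to a seller with probability $mn/(N(N-1))$. This gives the formula.

For uniform $F$, we have $\mathbb E[y_n-y_{n+1}]=1/(N+1)$ and
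$$
W^*=\sum_{r=1}^n\frac{N+1-r}{N+1}-\frac n2=\frac{mn}{2(N+1)}.
$$
For general $F$, passing to quantiles changes every difference of types by a factor between $1/L$ and $L$. The bound follows. ∎

Wilson's account also predicts that price changes cannot be forecast. Here their drift is bounded by the expected fall in the discount factor between trades.

**Proposition 1.** *Condition on the $k$th trade occurring between types $(v,c)$, at discount factor $X$ and price $P$. Let $X'$ and $P'$ belong to the next trade, with $X'=0$ if there is none. Then*
$$
\big|\mathbb E[X'(P'-P)]\big|\le(v-c)\,\big(X-\mathbb E[X']\big).
$$

## 5 Beliefs After a Deviation

In Lemma 4, an irregular bid convinces each seller that all other traders have high types. Our equilibrium concept permits this. The stronger concept of Fudenberg and Tirole (1991) does not, because it lets the belief about a trader respond only to that trader's own behavior. Either of two changes to the rules lets us meet this requirement.

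**Proposition 2.** *Suppose traders are impatient. In each market below, the outcome of Theorem 2 arises in an equilibrium with common, independent beliefs, in which the belief about a trader responds only to his own behavior.*

*(a) Anyone may quote at any time, but quotes precede acceptances in a tie.*

*(b) Acceptances precede quotes, but only its author may replace a standing quote. An acceptor names a price at least as favorable to the author as the quote, and the best price is executed.*

In (a), a deviation ends trade, because everyone expects any attractive quote to be withdrawn before it can be accepted. In (b), trade continues after a deviation. A deviating buyer is believed to have value $1$, and the sellers compete for his business. He can still buy, but on no better terms than in equilibrium. So no threat to close the market is needed to stop a leader from speeding up his auction.

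## 6 Conclusion

With identically distributed independent types, waiting games and Dutch auctions form an equilibrium of the continuous double auction if traders are impatient. If they are patient and both sides have competition, this pattern is impossible. The equilibrium is explicit, and its losses vanish at the same rate as in a call market.

Two questions remain. Lemma 2 uses the equality of the buyers' and sellers' distributions, and we do not know whether a Wilson equilibrium exists in general with unequal distributions or affiliated types. We also do not know whether the baseline market, in which quotes both bind and can be interrupted, admits beliefs of the kind in Proposition 2.

## Appendix A: Proofs for Sections 3.2 and 4

*Proof of Lemma 1.* By (1), $X_l(v,c)$ is nondecreasing in $v$ and nonincreasing in $c$ and $l$. Raising $s$ weakly lowers the buyer's rank $l$ and hence $c_l$. Raising another buyer's value weakly raises $l$, and raising a cost weakly raises $c_l$. This proves the claims about $x^B$, and $x^S$ is symmetric.

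Let $\phi(s)=R^B(s)+(w-s)x^B(s)$. For $s<s'\le w$,
$$
\phi(s')-\phi(s)=\int_s^{s'}\big(x^B(u)-x^B(s)\big)\,du+(w-s')\big(x^B(s')-x^B(s)\big)\ge0 .
$$
For $s>w$, we have $\phi(s)-\phi(w)=\int_w^s(x^B(u)-x^B(s))\,du\le0$. ∎

*Proof of Lemma 2.* The statement depends on types only through their quantiles, so take $F$ uniform. Put $i=m-k$ and $j=n-k$, and let
$$
\alpha=\Big(\frac sv\Big)^i,\quad\alpha_0=\Big(\frac cv\Big)^i,\quad
\beta=\Big(\frac{1-s}{1-c}\Big)^j,\quad\beta_0=\Big(\frac{1-v}{1-c}\Big)^j .
$$
Let $(v',c')=(v_{k+1},c_{k+1})$, and let $I$ be the indicator of $c'<s<v'$. Set $I=0$ if $i=0$ or $j=0$.

With probability $\alpha$, the $k$th buyer keeps his rank when he behaves as type $s$. Otherwise $v'>s$, and he falls behind that buyer. He then faces $i-1$ buyers drawn below $v'$ and the sellers from $c'$ upward, exactly as the $(k+1)$st buyer does. He gets nothing unless $c'<s$. The same reasoning applies to the seller. Hence
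$$
\begin{aligned}
\lambda_k^B(s\mid v,c)&=\alpha X_k(s,c)+\mathbb E\big[I\,\lambda^B_{k+1}(s\mid v',c')\big],\\
\lambda_k^S(s\mid v,c)&=\beta X_k(v,s)+\mathbb E\big[I\,\lambda^S_{k+1}(s\mid v',c')\big].
\end{aligned}\tag{5}
$$
By (1), $\alpha X_k(s,c)=\alpha-\alpha_0\beta$ and $\beta X_k(v,s)=\beta-\alpha\beta_0$.

We use backward induction on $k$. If $i,j\ge1$, the induction hypothesis shows that the two expectations in (5) sum to
$$
\begin{aligned}
\mathbb E[I\,X_{k+1}(v',c')]
&=\frac{ij}{v^i(1-c)^j}\int_c^s\!\!\int_s^v\Big[(v')^{i-1}(1-c')^{j-1}-(c')^{i-1}(1-v')^{j-1}\Big]dv'\,dc'\\
&=(1-\alpha)(1-\beta)-(\alpha-\alpha_0)(\beta-\beta_0).
\end{aligned}
$$
In the base case, where $i=0$ or $j=0$, both expectations are zero and so is the last expression. In all cases,
$$
\lambda^B_k+\lambda^S_k=\alpha-\alpha_0\beta+\beta-\alpha\beta_0+(1-\alpha)(1-\beta)-(\alpha-\alpha_0)(\beta-\beta_0)=1-\alpha_0\beta_0 ,
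$$
which is $X_k(v,c)$. ∎

*Proof of Lemma 3.* For $s\in(c,v)$, let $H(s)=\lambda_k^S/(\lambda_k^B+\lambda_k^S)$. Set $H(s)=1$ for $s\le c$ and $H(s)=0$ for $s\ge v$. By (2) and Lemma 2, $P_k(v,c)=\int_0^1H(s)\,ds$.

By (5), $\lambda^B_k$ and $\lambda^S_k$ are positive and continuous in $(v,c)$ when $c<s<v$. So $0<H<1$ on $(c,v)$, which gives $c<P_k<v$. Dominated convergence gives continuity.

Raising $v$ or $c$ raises the other traders' types in the sense of first-order stochastic dominance. By Lemma 1, it weakly lowers $\lambda_k^B(s)$ and weakly raises $\lambda_k^S(s)$. Thus $H(s)$ weakly rises for every $s$. It rises strictly for those $s$ that enter or leave $(c,v)$. ∎

*Proof of Lemma 4.* Call an irregular history *high* if the most recent quote was a bid, and *low* otherwise. We describe high histories. Low histories are their mirror image.

At a high history, each seller believes that all other remaining traders have type $1$. Strategies are as follows.

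- Sellers never quote. A seller with cost below $1$ accepts as soon as the standing bid equals $1$. A seller with cost $1$ never accepts.
- A buyer with value $1$ immediately posts the constant bid $1$, unless that bid is standing.
- Any other buyer immediately withdraws his own standing bid, unless it is identically zero. He does nothing else.

A seller with cost below $1$ expects to sell at once at price $1$, which is his best possible outcome. A seller with cost $1$ cannot earn more than zero.

Whatever a buyer does, and whatever the others' types, the history stays high and he can buy only at price $1$. He therefore earns at most zero. A buyer with value $1$ earns exactly zero. Any other buyer avoids all trade by following his strategy, apart from an acceptance at the present instant, which no action of his can prevent. So buyers' strategies are optimal under any beliefs, and we let those beliefs follow Bayes' rule wherever it applies.

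A history becomes high through an irregular bid at a regular history, or through a bid at a low history. No type that the sellers consider possible makes either move. Their new beliefs are therefore unrestricted, and keeping these degenerate beliefs afterward is consistent with Bayes' rule. ∎

*Proof of Proposition 1.* Use the notation of (5). By (2),
$$
X'(P'-c)=\int_c^v\Big(X'\,\mathbf 1\{s\le c'\}+I\,\lambda^S_{k+1}(s\mid v',c')\Big)ds .
$$
If $c'\ge s$, then $X'\le X_k(v,s)$. So the first term has expectation at most $\beta X_k(v,s)$, and (5) gives $\mathbb E[X'(P'-c)]\le X(P-c)$. Equivalently,
$$
\mathbb E[X'(P'-P)]\le(P-c)(X-\mathbb E[X']).
$$
The same argument for the buyer gives $\mathbb E[X'(P-P')]\le(v-P)(X-\mathbb E[X'])$. ∎

## Appendix B: Patient Traders

*Proof of Theorem 1.* Let buyers have distribution $G$ and sellers have distribution $F$. Suppose that a Wilson equilibrium exists.

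Pause the game at a history on the path, and consider a trader who is not the leader. Let $q(s)$ be the probability that his type $s$ eventually trades. Each type can adopt any other type's continuation strategy. A buyer with value $w$ earns between $0$ and $w$, and a seller with cost $z$ earns between $0$ and $1-z$. The envelope theorem (Milgrom and Segal 2002) therefore gives the continuation payoffs
$$
U^B(w)=\int_0^wq(s)\,ds,\qquad U^S(z)=\int_z^1q(s)\,ds.\tag{6}
$$
Let $v^*$ and $c^*$ be the limits of the cutoffs in the first waiting game.

**Case 1: $v^*\le c^*$.** Whenever $v_1>c_1$, someone leads and the first pair trades. Pause the waiting game when its cutoffs $(v,c)$ satisfy $v-c=\varepsilon>0$.

For $s\in(c,v)$, let $B$ count the buyers above $s$ and let $S$ count the sellers below $s$. These are independent binomial variables, with success probabilities $a(s)=1-G(s)/G(v)$ and $b(s)=1-\bar F(s)/\bar F(c)$.

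A buyer of type $s$ trades if all other buyers and some seller are below $s$. By (6), the buyers' total expected payoff is thus at least
$$
\int_c^v m\,a(1-a)^{m-1}\Pr(S\ge1)\,ds=\int_c^v\Pr(B=1,\,S\ge1)\,ds .
$$
Likewise, the sellers' total is at least $\int_c^v\Pr(S=1,\,B\ge1)\,ds$. The expected surplus is at most $\int_c^v\mathbb E\min\{B,S\}\,ds$. Since payoffs sum to the surplus,
$$
\int_c^v\Pr(B=S=1)\,ds\le\int_c^v\mathbb E\big[\min\{B,S\}\,\mathbf 1\{B,S\ge2\}\big]\,ds.\tag{7}
$$

Put $a_0=a(c)$, $b_0=b(v)$, and $\eta=1/(3L^2)$. On the middle third of $(c,v)$, the density bounds give $a\ge\eta a_0$ and $b\ge\eta b_0$, as well as $1-a\ge\eta$ and $1-b\ge\eta$. So the left side of (7) is at least $\frac\varepsilon3\,mn\,\eta^Na_0b_0$.

The integrand on the right is at most $\mathbb E[B(B-1)S(S-1)]\le(mn\,a_0b_0)^2$. Hence $a_0b_0\ge\eta^N/(3mn)$. But either $v\ge1/2$ or $c\le1/2$, so $a_0b_0\le\min\{a_0,b_0\}\le2L^2\varepsilon$. This is a contradiction for small $\varepsilon$.

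**Case 2: $v^*>c^*$.** We first bound a leader's profit. Pause just after a buyer with value $w>v^*$ leads, when the sellers' cutoff is $c\le c^*$. Fix a seller with cost $z$. Let $y$ be the lowest cost among the other sellers, and let $q(s\mid y)$ be the probability that his type $s$ trades, given $y$.

If $y<z$, his conditional payoff is $\int_z^1q(s\mid y)\,ds$. For $y<w$, this is (6) applied just after the first trade, which reveals $y$. For $y\ge w$, both quantities are zero. Subtracting this from (6) at the present history shows that his expected payoff on the event $y>z$ is
$$
\mathbb E\Big[\mathbf 1\{y>z\}\int_z^1q(s\mid y)\,ds\Big].
$$
Type $s$ trades only if $s<w$ and, in addition, $s<y$ or $s<v_2$. Averaging over $z$ and summing over sellers, the lowest-cost seller earns in expectation at most
$$
\mathbb E\big[(\min\{w,\max\{c_2,v_2\}\}-c_1)^+\big].
$$
The first trade creates expected surplus $\mathbb E[(w-c_1)^+]$. So the leader earns at least $\mathbb E[(w-\max\{c_2,v_2\})^+]$. This is continuous and positive for $(w,c)\in[v^*,1]\times[0,c^*]$, and hence is at least some $\gamma>0$. A symmetric bound holds for leading sellers.

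Let $t^*\le T$ be the first time at which both cutoffs have reached their limits. Trade has positive probability, so $t^*>0$. At least one cutoff, say $v(t)$, differs from its limit at every $t<t^*$. As $w\downarrow v^*$, the time $t_w$ at which type $w$ leads therefore tends to $t^*$.

Fix a type $u\in(0,v^*)$ with $v^*-u<\gamma/2$. He never leads in the first waiting game. His continuation payoff at $t_w$ is at most the probability that someone else leads later, which tends to zero. By imitating $w$, he earns at least $\gamma-(w-u)$, which exceeds $\gamma/2$ for $w$ near $v^*$. This contradicts optimality. ∎

## Appendix C: Proof of Proposition 2

*Part (a).* Keep the strategies and beliefs at regular histories. After the first irregular quote, all beliefs stay fixed. The author of a standing quote withdraws immediately unless he has already done so, and nobody does anything else.

No quote is then accepted. Since quotes have priority, a deviating acceptor can trade only at a bid of $0$ or an ask of $1$. So nobody can earn more than zero, and everyone earns zero by conforming. This replaces Lemma 4. At regular histories, a tie with another trader has probability zero, so the proof of Theorem 2 is unchanged.

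*Part (b).* Regular play is as before, except that the timetable is $\delta(t)=D\,X_k$ for a scale $D$ that starts at $1$. In a regular Dutch auction, acceptors name the standing price, and the price named does not affect beliefs.

**Play after a deviation.** Suppose buyer $d$ posts an irregular bid in stage $k$, at cutoffs $(v,c)$. Irregular asks are treated symmetrically. Nobody can interrupt a leader, so no other remaining trader has been revealed. The others now believe that $d$ has value $1$, and their beliefs about one another do not change.

Regard the remaining traders as a new market, and let $\tilde x^S$ and $\tilde R^S$ refer to it. Formula (1) depends only on the numbers of traders left, so it has the same form in the new market. If $j=n-k=0$, set $p(z)=1$. If $j\ge1$, set
$$
p(z)=z+\mathbb E_z[\tilde R^S(z)].
$$
Under $\mathbb E_z$, buyer $d$ has value $1$, the other buyers are drawn below $v$, one seller has cost $z$, and the other sellers are drawn above $z$.

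When $j\ge1$, a seller who ranks first has $\tilde x^S=1$. So $p(z)=\int_0^1\mathbb E_z[\tilde x^S(s)]\,ds$, where the integrand equals $1$ for $s\le z$ and is below $1$ for $s>z$. As in Lemma 3, $p$ is continuous and strictly increasing, with $p(1)=1$.

Until $d$ trades, a seller with cost $z$ accepts as soon as the bid is at least $p(\max\{z,c\})$, and names that price. The cutoff $c$ is updated by Bayes' rule, and a price below $p(c)$ is read as $p(c)$. If updating would move $c$ to $1$, the sellers have deviated, and $c$ returns to its value at $d$'s first irregular bid.

Buyer $d$ immediately posts a constant bid equal to his true value, unless it is already standing. This is optimal, since the sellers' prices do not fall with time and he has no other way to trade. If he trades at time $t$ and price $p(z)$, regular play resumes in the new market from cutoffs $(v,z)$, with $D=\delta(t)$. If $z\ge v$, no further quote is regular.

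**The deviation does not pay.** Let $x^B$ and $R^B$ be $d$'s functions in the old market. We claim that for every value $w$,
$$
(w-p(z))^+\le\mathbb E_z[R^B(w)].\tag{8}
$$
This is immediate if $j=0$. For $j\ge1$, we first show that
$$
\mathbb E_z[x^B(s)]+\mathbb E_z[\tilde x^S(s)]\ge1\qquad\text{for all }s\in(z,1).
$$
Use the notation from the proof of Lemma 2, with $z$ in place of $c$.

If $s\ge v$, the second term is $\beta$, and the first is at least $X_k(s,z)\ge1-\beta$.

If $s<v$, the first term is $\lambda^B_k(s\mid v,z)$. The second is $\lambda_k^S(s\mid v,z)+\beta(1-X_k(v,s))$. By Lemma 2 they sum to $1-\alpha_0\beta_0+\alpha\beta_0\ge1$.

Integrating over $s$ gives $1-p(z)\le\mathbb E_z[R^B(1)]$. Since $0\le x^B\le1$, we have $R^B(w)\ge\max\{0,R^B(1)-(1-w)\}$. This proves (8).

At a regular history, $\delta(t)\le D$. By (8), an irregular bid earns at most $D$ times the conditional expectation of $R^B(w)$. By the equality in (4) and Lemma 1, so does any regular trade. Hence no strategy earns more than $D\,\mathbb E[R^B(w)]$. As in Theorem 2, the prescribed strategy attains this bound for every type that the other traders consider possible. The same holds for sellers.

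**Sellers' responses are optimal.** While $d$'s irregular bid stands, sellers expect him to bid $1$ at once. If $j=0$, accepting only that price is clearly optimal.

Let $j\ge1$, and consider a seller with cost $z\ge c$. If he sells to $d$, he learns that his rivals' costs exceed some $s$, and he receives at most $p(s)$. By the sellers' version of Lemma 1,
$$
p(s)-z=\mathbb E_s\big[\tilde R^S(s)+(s-z)\tilde x^S(s)\big]\le\mathbb E_s[\tilde R^S(z)].
$$
If a rival sells to $d$, the bound for regular histories applies. So he earns at most $\delta(t)\,\mathbb E[\tilde R^S(z)]$, and conforming attains this. A seller with cost below $c$ also does best to name $p(c)$. That choice is optimal for type $c$, and it yields an immediate sale with certainty. The other buyers have no available action.

**Remaining types.** At a regular history, types that the others consider impossible may be assigned any best response. One exists. Such a trader faces at most $2\min\{m,n\}$ more rounds before he quotes irregularly or his play ends. His best irregular quote is the constant one at his own type. In each round he therefore chooses among finitely many actions, and a time in a compact interval whose endpoint $T$ means never. Rivals' moves have atomless times, and the value of each action is continuous in its time. Backward induction, choosing the earliest maximizer, gives an optimal strategy. ∎
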